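\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{de}{Definition}[section]
\newtheorem{theo}[de]{Theorem}
\newtheorem{prop}[de]{Proposition}
\newtheorem{lemma}[de]{Lemma}
\newtheorem{cor}[de]{Corollary}
\newtheorem{theointro}{Theorem}
\newtheorem{corintro}[theointro]{Corollary}
\theoremstyle{remark}
\newtheorem{ex}[de]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\catm}{\mathrm{CAT}(-1)}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{Failure of Connes rigidity in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Connes conjectured that an ICC group with property (T) is determined by its von Neumann algebra. We show that this fails for hyperbolic groups, and that the von Neumann algebra does not even determine their large-scale geometry.

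For every $k$, we construct $k$ ICC hyperbolic groups with property (T) that have isomorphic group factors and pairwise non-homeomorphic Gromov boundaries. The isomorphisms already hold for the complex group algebras, with their involutions and traces.

These groups are virtually torsion-free. We deduce that there are torsion-free hyperbolic groups with property (T) that are not quasi-isometric, but whose factors have finite index in a common factor. We also show that the description of automorphisms of property (T) group factors predicted by Jones fails for a hyperbolic group.
\end{abstract}

\section*{Introduction}

The von Neumann algebra $LG$ of an infinite countable group $G$ is a $\mathrm{II}_1$ factor exactly when $G$ is \emph{ICC}, that is, when all its nontrivial conjugacy classes are infinite. Connes \cite{Con} conjectured that two ICC groups with Kazhdan's property (T) are isomorphic as soon as their factors are. The first groups determined by their factor were found by Ioana, Popa and Vaes \cite{IPV}, and the first ones with property (T) by Chifan, Ioana, Osin and Sun \cite{CIOS}.

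Two developments took place in 2026. Counterexamples to the conjecture were announced \cite{OAI}; as far as we know, they all have an infinite abelian normal subgroup. In the opposite direction, a classification of finite-index bimodules was announced for the factors of lattices with property (T) over local fields of characteristic zero; see \cite{CK}. Our proofs depend on neither announcement.

It remains to understand the groups for which boundary methods work best. Boutonnet, Ioana and Peterson \cite{BIP} isolated a dynamical property, proper proximality, which constrains the Cartan subalgebras of the associated factors. Horbez, Huang and L\'ecureux \cite{HHL} established it for many nonpositively curved groups, including the nonelementary groups acting geometrically on $2$-dimensional piecewise Euclidean $\mathrm{CAT}(0)$ complexes; see \cite{OTY} for recent work. When $G$ is nonelementary hyperbolic, more is known: $LG$ is strongly solid \cite{CS}, and the factor of every free ergodic probability measure-preserving action has a unique Cartan subalgebra \cite{PV}. These results all exploit the geometry of $G$ at infinity. One is led to ask whether, in the presence of property (T), the factor $LG$ remembers the hyperbolic group $G$, or at least its boundary.

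We show that it remembers neither. Let $\tau_G$ be the canonical trace on $\CC G$. Say that $G$ and $G'$ are \emph{algebraically $W^*$-equivalent} if there is a $*$-isomorphism $\theta:\CC G\to\CC G'$ with $\tau_{G'}\circ\theta=\tau_G$. Such a map extends to a unitary $\ell^2G\to\ell^2G'$, and therefore to isomorphisms $LG\cong LG'$ and $C^*_r(G)\cong C^*_r(G')$.

\paragraph*{Triangles of finite groups.} Our first examples are explicit.

\begin{theointro}\label{ti:triangle}
There exist two non-isomorphic ICC groups with property (T), each acting properly and cocompactly on a $2$-dimensional $\catm$ complex, which are algebraically $W^*$-equivalent.
\end{theointro}

Both are triangles of finite $2$-groups, with vertex groups of orders $2^{45}$, $2^{45}$ and $2^{15}$. We tell them apart by their abelianizations.

\paragraph*{Hyperbolic groups with different boundaries.} In view of Theorem~\ref{ti:triangle}, one might still hope that $LG$ determines $G$ up to finite index, or up to quasi-isometry. Our main theorem rules this out.

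\begin{theointro}\label{ti:main}
For every $k\ge 2$, there exist groups $\Gamma_1,\dots,\Gamma_k$ with the following properties.
\begin{enumerate}
\item Each $\Gamma_s$ is hyperbolic, ICC and virtually torsion-free, and has property (T).
\item The groups $\Gamma_s$ are algebraically $W^*$-equivalent. In particular $L\Gamma_1\cong\dots\cong L\Gamma_k$.
\item The torsion subgroup of the \v{C}ech cohomology group $\check H^2(\partial\Gamma_s;\ZZ)$ has exponent $2^s$.
\end{enumerate}
In particular, the boundaries $\partial\Gamma_s$ are pairwise non-homeomorphic, and no two of the groups $\Gamma_s$ are quasi-isometric or commensurable.
\end{theointro}

\paragraph*{Applications to von Neumann algebras.} Our isomorphisms are built from finite subgroups, but their effect survives the passage to torsion-free subgroups of finite index.

\begin{corintro}\label{ci:torsion-free}
For every $k\geq 2$, there is a $\mathrm{II}_1$ factor that contains finite-index subfactors isomorphic to $L\Lambda_1,\dots,L\Lambda_k$, where the $\Lambda_s$ are torsion-free nonelementary hyperbolic groups with property (T) and with pairwise non-homeomorphic boundaries.
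\end{corintro}

A companion of Connes' conjecture, due to Jones \cite{Jon}, predicts that if $G$ is ICC with property (T), then every automorphism of $LG$ is \emph{standard}. This means that it has the form $u_g\mapsto\chi(g)\,wu_{\delta(g)}w^*$, for a character $\chi$ of $G$, an automorphism $\delta$ of $G$ and a unitary $w\in LG$.

\begin{theointro}\label{ti:jones}
There is an ICC group $G$ with property (T), acting properly and cocompactly on a $2$-dimensional $\catm$ complex, such that $LG$ has a non-standard automorphism of order $2$.
\end{theointro}

\paragraph*{About the proofs.} The starting point is that $\ZZ/4$ and $(\ZZ/2)^2$ have the same group algebra: they are dual to two group laws on a single set, which differ by a carry. Changing the law on the dual of an abelian normal subgroup is a classical source of isomorphisms between group factors, and, as we understand it, it also underlies \cite{OAI}. Hyperbolic groups with trivial finite radical have no such normal subgroup. We therefore change the law on an \emph{edge group} of a triangle of groups.

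For this to be possible, the two adjacent vertex groups must accommodate the change. We build them from a polynomial code which is a subgroup for several laws at once, in the spirit of the $\ZZ/4$-linear codes of \cite{HKCSS}. The large minimum distance of this code yields property (T), through the angle criterion of Ershov and Jaikin-Zapirain \cite{EJ}. Similar hyperbolic triangles of $p$-groups with property (T) were studied by Caprace, Conder, Kaluba and Witzel \cite{CCKW}.

An isomorphism of group algebras defined by generators and relations has no obvious reason to preserve the trace. Proposition~\ref{prop:trace} shows that it does as soon as it is unitary on the span of the generators. This criterion passes to quotients, so we may add relations freely, provided that the isomorphism respects them.

To change the boundary, we use the code to build a $2$-complex whose first homology group is the dual code. The exponent of this group depends on the law. As in the work of Bestvina and Mess \cite{BM} and of Dranishnikov \cite{Dra}, this torsion appears at infinity in a hyperbolic Coxeter group. Finally, we insert the Coxeter group into a quotient of our triangle group, using small cancellation and Dehn filling. This last step follows a familiar pattern; compare \cite{AMO}.

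\paragraph*{Perspectives.} The groups in Theorems~\ref{ti:triangle} and~\ref{ti:main} have torsion. We do not know whether two non-isomorphic torsion-free hyperbolic groups with property (T) can have isomorphic factors; Corollary~\ref{ci:torsion-free} gives this only up to finite index. We also do not address whether infinitely many hyperbolic groups with property (T) can share one factor, or whether the groups $\Gamma_s$ are measure equivalent.

\paragraph*{Organization of the paper.} Section~\ref{sec:trace} contains the criterion for preserving the trace. Section~\ref{sec:triangles} constructs the triangle groups and proves Theorem~\ref{ti:triangle}. The Coxeter groups are studied in Section~\ref{sec:coxeter}, and Theorem~\ref{ti:main} is proved in Section~\ref{sec:main}. Corollary~\ref{ci:torsion-free} and Theorem~\ref{ti:jones} are derived in Section~\ref{sec:vn}.

\section{Isomorphisms of group algebras and traces}\label{sec:trace}

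A \emph{marking} of a group $G$ is a finite set $S$, together with a map $S\to G$ whose image generates $G$ as a monoid. This map need not be injective. For $n\ge 1$, let
\[
m_n:\ell^2(S)^{\otimes n}=\ell^2(S^n)\to\CC G
\]
be the linear map that sends a word to its value in $G$.

Given marked groups $(G,S)$ and $(G',S')$, we say that a $*$-isomorphism $\theta:\CC G\to\CC G'$ is \emph{unitary on generators} if there is a unitary $u:\ell^2(S)\to\ell^2(S')$ such that $\theta\circ m_1=m_1'\circ u$.

\begin{prop}\label{prop:trace}
If $\theta$ is unitary on generators, then $\tau_{G'}\circ\theta=\tau_G$.
\end{prop}

\begin{proof}
Let $F_n\subseteq\CC G$ be the span of $1$ and of the images of $m_1,\dots,m_n$, with $F_0=\CC 1$. For $n\geq 1$, let $J_n=m_n^{-1}(F_{n-1})$. Define $F'_n$ and $J'_n$ similarly. As $\theta\circ m_n=m'_n\circ u^{\otimes n}$, we have $\theta(F_n)=F'_n$ and $u^{\otimes n}J_n=J'_n$. Since $u^{\otimes n}$ is unitary, it also maps $J_n^\perp$ onto $J_n'^\perp$.

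Every word of length $n$ whose value is the identity belongs to $J_n$. A vector $\xi\in J_n^\perp$ thus has coefficient $0$ on each of these words, and so $\tau_G(m_n\xi)=0$. The same reasoning applied to $u^{\otimes n}\xi$ gives $\tau_{G'}(\theta(m_n\xi))=0$.

Now $F_n=F_{n-1}+m_n(J_n^\perp)$. By induction, $\tau_G$ and $\tau_{G'}\circ\theta$ agree on every $F_n$, hence on $\CC G$.
\end{proof}

A marking of a group induces a marking of each of its quotients. We therefore get the following.

\begin{cor}\label{cor:quotient}
Let $\theta:\CC G\to\CC G'$ be unitary on generators, and let $\bar G$ and $\bar G'$ be quotients of $G$ and $G'$. If $\theta$ maps the kernel of $\CC G\to\CC\bar G$ onto the kernel of $\CC G'\to\CC\bar G'$, then $\bar G$ and $\bar G'$ are algebraically $W^*$-equivalent. \qed
\end{cor}

\section{Triangles of finite groups}\label{sec:triangles}

Throughout this section, we fix an integer $d\ge1$ and a finite field $\FF$ of characteristic $2$, of cardinality $q>8d$.

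\subsection{Codes with several group laws}

\begin{de}
A \emph{weighted space} is a set $V=\FF^m$, with $m\geq 1$, whose coordinates are given weights $w_1,\dots,w_m\in\{1,\dots,d\}$. An \emph{admissible law} on $V$ is an abelian group law $\oplus$ with neutral element $0$, such that for every $i$, the $i$-th coordinate of $v\oplus v'$ is a polynomial in $(v,v')$ of weighted degree at most $w_i$.
\end{de}

Ordinary addition is admissible, and so is a product of admissible laws on a product of weighted spaces.

\begin{ex}\label{ex:laws}
Let $V=\FF^d$, with $w_i=i$. Let $s\ge 1$ be such that $r=2^{s-1}\le d$. Identify $(v_1,\dots,v_r)$ with $1+v_1t+\dots+v_rt^r\in\FF[t]/(t^{r+1})$. Define $\oplus_s$ by multiplying these truncated series and adding the remaining coordinates. For $i\le r$, we have
\[
(v\oplus_s v')_i=v_i+v'_i+\sum_{0<j<i}v_jv'_{i-j},
\]
so $\oplus_s$ is admissible. Since $(1+y)^{2^e}=1+y^{2^e}$, the exponent of $(V,\oplus_s)$ is the least power of $2$ exceeding $r$, namely $2^s$.
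\end{ex}

The \emph{code} of a weighted space $V$ is the set $C$ of all maps $f:\FF\to V$ whose $i$-th coordinate is a polynomial of degree at most $2w_i$, for every $i$. It is invariant under translations of the variable, and it does not depend on any law. For every admissible law, $C$ is closed under the pointwise operation, so it is a subgroup of the finite group $V^\FF$. We will use two more properties.
\begin{itemize}
\item[(C1)] The values of $f\in C$ at three distinct points can be prescribed arbitrarily.
\item[(C2)] A nonzero $f\in C$ takes the value $0$ at no more than $2d$ points.
\end{itemize}

Fix an admissible law. Let $N=\widehat C$ be the group of characters of $C$. For $x\in\FF$, let
\[
A_x=\{\chi\circ\ev_x\mid\chi\in\widehat V\}\subseteq N,
\]
where $\ev_x(f)=f(x)$. We write $A=A_0$, and identify this group with $\widehat V$. The subgroups $A_x$ generate $N$, because the evaluations separate points of $C$. By (C1), the sum of any three of them is direct. By (C2), a nontrivial character of $N$ is trivial on at most $2d$ of them. The additive group of $\FF$ acts on $N$ by translation, and permutes the $A_x$ simply transitively.

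\subsection{The triangle groups}

Let $U$ be the group of upper unitriangular $3\times3$ matrices over $\FF$. It is generated by its two simple root subgroups $B_1,B_2\cong(\FF,+)$, and its abelianization is $B_1\times B_2$. For $j\in\{1,2\}$, let
\[
P_j=N\rtimes B_j=\langle A,B_j\rangle .
\]
We define $T=T(V,\oplus)$ as the quotient of $P_1*P_2*U$ obtained by identifying the two copies of each of $A$, $B_1$ and $B_2$. This is a triangle of groups with vertex groups $P_1,P_2,U$, edge groups $A,B_1,B_2$, and trivial face group. We mark $T$ by the set $A\sqcup B_1\sqcup B_2$. \emph{When $N$ and the $A_x$ are viewed inside $T$, we always mean their copies in $P_1$.}

Each vertex group has the form $M\rtimes B$, where $B$ is one of its edge groups, and $M$ is abelian and generated by the conjugates $D_b$ ($b\in B$) of the other edge group $D$. For $U$, take $B=B_2$ and $D=B_1$; then the $D_b$ are $q$ distinct lines in the plane $M\cong\FF^2$.

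\begin{lemma}\label{lem:local}
Let $G=M\rtimes B$ and $D$ be as above.
\begin{enumerate}
\item The coset graph of $G$ with respect to $D$ and $B$ has girth at least $8$ if $G=P_j$, and at least $6$ if $G=U$.
\item Let $\varepsilon=\sqrt{2d/q}$. In a unitary representation of $G$ without nonzero invariant vectors, we have $|\langle\xi,\eta\rangle|\le\varepsilon\|\xi\|\|\eta\|$ whenever $\xi$ is $D$-invariant and $\eta$ is $B$-invariant.
\end{enumerate}
\end{lemma}

\begin{proof}
A cycle of length $2n$ gives a relation $a_1b_1\cdots a_nb_n=1$, with $a_i\in D\setminus\{1\}$ and $b_i\in B\setminus\{1\}$. Then $b_1\cdots b_n=1$, so $n\geq 2$. We also get a relation between nontrivial elements of the groups $D_{c_i}$, where $c_i=b_1\cdots b_{i-1}$. If $n\le3$, the $c_i$ are distinct. The first assertion follows, since the sum of any three of the $D_b$ is direct in $P_j$, and the sum of any two is direct in $U$.

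For the second assertion, write $p_H$ for the projection onto the $H$-invariant vectors. The vector $p_M\eta$ is $G$-invariant, hence zero. A nontrivial character of $M$ is trivial on at most $2d$ of the $D_b$. Decomposing $\eta$ along characters of $M$, we get
\[
\|p_D\eta\|^2=\frac1q\sum_{b\in B}\langle p_{D_b}\eta,\eta\rangle\le\frac{2d}{q}\|\eta\|^2 . \qedhere
\]
\end{proof}

\begin{prop}\label{prop:T}
The group $T$ has the following properties.
\begin{enumerate}
\item It acts properly and cocompactly on a $2$-dimensional $\catm$ complex. The groups $P_1,P_2,U$ embed in $T$, and every finite subgroup of $T$ is conjugate into one of them.
\item It has property (T).
\item For every $a\in A\setminus\{1\}$, the subgroup $\langle a,U\rangle$ is infinite.
\item An infinite subgroup of $T$ with property (T) normalizes no nontrivial finite subgroup of $T$. In particular, $T$ is ICC.
\item There are a finite group $Q$ and a homomorphism $\rho:T\to Q$ which is injective on all finite subgroups.
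\item The abelianization of $T$ is $A\times B_1\times B_2$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Take a hyperbolic triangle with angle $\pi/4$ at the vertices carrying $P_1$ and $P_2$, and angle $\pi/3$ at the vertex carrying $U$. By Lemma~\ref{lem:local}, all cycles in the links have length at least $2\pi$. The theorem of Gersten and Stallings \cite{Sta}, see also \cite[Theorem~II.12.28]{BH}, shows that the triangle of groups is developable. Its development $X$ is $\catm$, and the triangle is a strict fundamental domain, with the prescribed stabilizers. Finite subgroups have fixed points in $X$, which gives the last claim.

(2) By \cite[Theorem~1.2]{EJ}, a group generated by three finite subgroups has property (T) if each pair satisfies the conclusion of Lemma~\ref{lem:local}(2) with some $\varepsilon<1/2$. This applies because $q>8d$.

(3) The group $U$ is larger than all edge stabilizers, so it fixes a single point of $X$, namely its vertex. The element $a$ fixes the opposite edge. If it also fixed this vertex, it would fix the whole triangle, which is impossible. So $\langle a,U\rangle$ has no fixed point.

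(4) A nontrivial finite subgroup fixes no interior point of a triangle. Its fixed set is thus a nonempty convex subset of the $1$-skeleton, that is, a tree. A subgroup with property (T) that normalizes it fixes a point of this tree, and is therefore finite. In particular, $T$ is a nonelementary hyperbolic group with no nontrivial finite normal subgroup, so it is ICC.

(5) Let $C'$ be the group of all maps $\FF^2\to V$ whose $i$-th coordinate is a polynomial of total degree at most $2w_i$. The group $U$ acts on $C'$ by translations, through $B_1\times B_2=\FF^2$. Let $Q=\widehat{C'}\rtimes U$. Restriction to the $j$-th coordinate axis is a $B_j$-equivariant surjection $C'\to C$. Dualizing gives an embedding $P_j\to Q$. These two embeddings agree on $A$, where they come from evaluation at the origin. Together with $U\subseteq Q$, they define $\rho$, and we conclude by (1).

(6) The translation-invariant elements of $C$ are the constants. Dually, $A$ maps isomorphically onto the coinvariants of $B_j$ in $N$. So the abelianization of $P_j$ is $A\times B_j$, and the claim follows.
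\end{proof}

\subsection{Changing the law}

Viewing characters as functions, we identify $\CC A$ and $\CC N$ with the algebras $\CC^V$ and $\CC^C$ of all complex functions on $V$ and on $C$.

\begin{prop}\label{prop:twist}
Let $\oplus$ and $\oplus'$ be admissible laws on a weighted space $V$. Let $\varphi:V\to V$ be a bijection such that $\varphi_*:f\mapsto\varphi\circ f$ preserves $C$. Then there is a $*$-isomorphism
\[
\theta_\varphi:\CC T(V,\oplus)\to\CC T(V,\oplus')
\]
which is the identity on $\CC U$, and is given by $h\mapsto h\circ\varphi^{-1}$ on $\CC^V$ and by $h\mapsto h\circ\varphi_*^{-1}$ on $\CC^C$. It is unitary on generators.
\end{prop}

\begin{proof}
The algebra $\CC T$ is the universal unital $*$-algebra generated by $\CC P_1$, $\CC P_2$ and $\CC U$, with their edge subalgebras identified. We have $\CC P_j=\CC^C\rtimes B_j$, and the inclusion $\CC A\to\CC P_j$ is given by composition with $\ev_0$. These data do not involve the law. The bijection $\varphi_*$ commutes with translations and satisfies $\ev_0\circ\varphi_*=\varphi\circ\ev_0$. It therefore induces compatible isomorphisms of the vertex algebras, which define $\theta_\varphi$.

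For either law, the characters form an orthonormal basis of $L^2(V)$, where $V$ has the uniform probability measure. Hence $h\mapsto h\circ\varphi^{-1}$ is unitary with respect to these two bases. As $\theta_\varphi$ fixes $B_1$ and $B_2$ pointwise, it is unitary on generators.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ti:triangle}]
Take $d=2$ and $q=32$, and consider the laws $\oplus_1$ and $\oplus_2$ on $V=\FF^2$ from Example~\ref{ex:laws}. Propositions~\ref{prop:twist} (with $\varphi=\mathrm{id}$) and~\ref{prop:trace} show that $T(V,\oplus_1)$ and $T(V,\oplus_2)$ are algebraically $W^*$-equivalent. By Proposition~\ref{prop:T}, their abelianizations have exponents $2$ and $4$, and they have all the other required properties.
\end{proof}

\section{Coxeter groups that detect the law}\label{sec:coxeter}

We keep the notation of Section~\ref{sec:triangles}, and fix a weighted space $V$ with an admissible law. Let $e$ be the exponent of the group $V$. Our goal is to construct a hyperbolic Coxeter group, acted on by $N$, from whose cohomology $e$ can be read off.

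\subsection{A complex of cosets}

For $I\subseteq\FF$, let $A_I\subseteq N$ be the subgroup generated by the $A_x$ with $x\in I$. Consider the pairs $(I,\alpha)$ with $|I|\le2$ and $\alpha\in N/A_I$, ordered by inclusion in both entries. Let $Z$ be the order complex of this poset. It is a finite $2$-dimensional simplicial complex with an action of $N$.

\begin{lemma}\label{lem:Z}
The group $H_1(Z;\ZZ)$ is finite of exponent $e$. For every point $z\in Z$, the map $H_1(Z\setminus\{z\};\ZZ)\to H_1(Z;\ZZ)$ is injective.
\end{lemma}

\begin{proof}
Let $\widetilde N=\bigoplus_{x\in\FF}A_x$, and let $C^\perp$ be the kernel of $\widetilde N\to N$. This group is dual to $V^\FF/C$, so its exponent divides $e$. By (C2), the maps supported at a given point of $\FF$ form a copy of $V$ that injects into $V^\FF/C$. So the exponent of $C^\perp$ is exactly $e$.

Define $\widetilde Z$ like $Z$, with $\widetilde N$ in place of $N$. By (C1), the group $C^\perp$ acts freely on $\widetilde Z$, with quotient $Z$.

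Let $Y_x$ be the cone over the finite set $A_x$, and call the points of $A_x$ its \emph{leaves}. If we drop the restriction $|I|\le 2$ in the definition of $\widetilde Z$, we obtain the contractible space $Y=\prod_xY_x$. The subspace $\widetilde Z$ consists of the points with at most two coordinates that are not leaves. We recover $Y$ from $\widetilde Z$ by adding the pairs $(I,\alpha)$ with $|I|\ge3$, in order of increasing $|I|$. Each step cones off a join of $|I|$ nonempty discrete sets, which is simply connected. Hence $\widetilde Z$ is simply connected, and $H_1(Z;\ZZ)\cong C^\perp$.

For the second assertion, it suffices to show that $H_2(Z)\to H_2(Z,Z\setminus\{z\})$ is onto. Call \emph{elementary sphere} the boundary of a cube in $Y$ which is a product of three arcs, each joining two leaves of one factor, and of a leaf in every other factor. Such a sphere lies in $\widetilde Z$. It lies below a single pair $(I,\alpha)$ with $|I|=3$, so by (C1) it projects injectively to $Z$. It is thus enough to show that, at every point $\tilde z\in\widetilde Z$, the local homology in degree $2$ is generated by elementary spheres.

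Let $I$ be the set of indices $x$ for which $\tilde z_x$ is not a leaf. Near $\tilde z$, the space $\widetilde Z$ is the product of $\prod_{x\in I}Y_x$ with the set $O$ of points of $[0,\infty)^{\FF\setminus I}$ having at most $2-|I|$ nonzero coordinates. The local homology is therefore
\[
\bigotimes_{x\in I}H_1(Y_x,Y_x\setminus\{\tilde z_x\})\otimes H_{2-|I|}(O,O\setminus\{0\}).
\]
The first factors are generated by arcs that join two leaves and pass through $\tilde z_x$. Since $O$ is a cone over a skeleton of a simplex, the last factor is generated by the boundaries of the coordinate orthants of dimension $3-|I|$. A product of such generators is the local class of an elementary sphere.
\end{proof}

\subsection{The Coxeter group and its cohomology}

We use Dranishnikov's \emph{special subdivision} of a $2$-dimensional simplicial complex. Cut each triangle into four using the midpoints of its edges. Cut the middle triangle into four in the same way. Finally, join each original vertex to the interior vertex facing it. The resulting complex is flag, and has no cycle of length $4$ without a diagonal; see \cite{Dra} or \cite[Section~2]{PSw}.

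Let $L$ be the special subdivision of $Z$, and let $W$ be the right-angled Coxeter group with nerve $L$. It is hyperbolic by Moussong's theorem \cite[Chapter~12]{Dav}. The group $N$ acts on $L$, hence on $W$.

Let $\Delta$ be the special subdivision of the order complex of $\{I\subseteq\FF\mid|I|\le2\}$, and let $\Delta^0$ be its vertex set. We embed $\Delta$ in $L$ via $I\mapsto(I,A_I)$. Every simplex of $L$ is a translate of exactly one simplex of $\Delta$. A vertex $v\in\Delta^0$ lies in the open simplex of $Z$ given by some chain of subsets of $\FF$. If $I(v)$ is the smallest of these subsets, then the stabilizer of $v$ is $A_{I(v)}$.

It follows that $W\rtimes N$ is obtained from $N$ by adding generators $r_v$, for $v\in\Delta^0$, and relations
\begin{equation}\label{eq:pres}
r_v^2=1,\qquad [r_v,r_w]=1\ \text{ for every edge $vw$ of $\Delta$},\qquad [r_v,A_x]=1\ \text{ for } x\in I(v).
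\end{equation}
Note that $\Delta$ and the sets $I(v)$ depend only on $\FF$.

\begin{prop}\label{prop:coxeter}
The torsion subgroup of $H^3(W;\ZZ W)$ has exponent $e$.
\end{prop}

\begin{proof}
By Davis's formula \cite[Section~8.5]{Dav}, there is an isomorphism of abelian groups
\[
H^3(W;\ZZ W)\cong\bigoplus_{w\in W}H^2(L\setminus\sigma_w;\ZZ),
\]
where $\sigma_w$ is the closed simplex of $L$ spanned by the descent set of $w$. The torsion subgroup of each summand is isomorphic to that of $H_1(L\setminus\sigma_w;\ZZ)$. For $w=1$ the simplex is empty, and we get exponent $e$ by Lemma~\ref{lem:Z}.

Let now $\sigma$ be a nonempty simplex of $L$. By construction of the subdivision, the smallest simplices of $Z$ containing its vertices are totally ordered by inclusion. Let $z$ be a vertex of $\sigma$ for which this simplex is minimal. Then $\sigma$ is a convex set containing $z$, and lies in the open star of $z$ in $Z$. Radial projection from $z$ shows that $Z\setminus\sigma$ and $Z\setminus\{z\}$ both deformation retract onto the complement of this open star. By Lemma~\ref{lem:Z}, the group $H_1(L\setminus\sigma;\ZZ)$ embeds in $H_1(Z;\ZZ)$, so its exponent divides $e$.
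\end{proof}

\section{Hyperbolic groups with different boundaries}\label{sec:main}

\subsection{Review on small cancellation and Dehn filling}

We use two results on relatively hyperbolic groups.

\begin{theo}[Osin {\cite[Theorem~2.4]{Osi10}}]\label{th:sc}
Let $G$ be hyperbolic relative to a subgroup $H$. Let $S\subseteq G$ be a subgroup that is not virtually cyclic, contains an element of infinite order not conjugate into $H$, and normalizes no nontrivial finite subgroup of $G$.

Then for all $g_1,\dots,g_n\in G$, there exist $w_1,\dots,w_n\in S$ such that $H$ embeds in $G/\ncl{g_1w_1,\dots,g_nw_n}$, and this quotient is hyperbolic relative to the image of $H$.
\end{theo}

The form of the relators is the one used in the proof in \cite{Osi10}. The hypothesis on $S$ is equivalent to $S$ being \emph{suitable} in Osin's sense, by \cite[Section~3]{AMO}.

\begin{theo}[Osin \cite{Osi07}, Sun \cite{Sun}]\label{th:filling}
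Let $G$ be hyperbolic relative to $H$. There is a finite set $\mathcal F\subseteq H\setminus\{1\}$ with the following property. Let $K$ be a normal subgroup of $H$ disjoint from $\mathcal F$, and put $\bar H=H/K$ and $\bar G=G/\ncl K$. Then:
\begin{enumerate}
\item $\bar H$ embeds in $\bar G$, and $\bar G$ is hyperbolic relative to $\bar H$;
\item $\ncl K$ is the free product of the conjugates $tKt^{-1}$, where $t$ ranges over some set of representatives of $G/H\ncl K$.
\end{enumerate}
\end{theo}

We also recall a consequence of the second assertion; compare \cite{PS}.

\begin{lemma}\label{lem:aspherical}
In this situation, the double mapping cylinder $\mathcal{Y}$ of $BG\leftarrow BH\to B\bar H$ is a classifying space for $\bar G$.
\end{lemma}

\begin{proof}
We have $\pi_1\mathcal{Y}=\bar G$. The universal cover of $\mathcal{Y}$ is obtained from $B\ncl K$ by attaching, for each element of $\bar G/\bar H$, a contractible space along a copy of $BK$. By the free product decomposition, the map $\bigoplus H_n(K)\to H_n(\ncl K)$ is an isomorphism for all $n\ge1$. By Mayer--Vietoris, the universal cover has no homology in degrees at least $2$. It is thus contractible.
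\end{proof}

\subsection{Construction of the groups}\label{sec:construction}

Fix $k\ge2$, let $d=2^{k-1}$, and choose $\FF$ with $q>8d$. For $1\le s\le k$, let $V_s$ be the weighted space $\FF^d$ with the law $\oplus_s$ of Example~\ref{ex:laws}. Let $E=\FF^m$, with all weights equal to $1$ and with ordinary addition. We take $m$ large enough that the $\ZZ/2$-vector space $\widehat E$ contains linearly independent elements $e_v$, indexed by $v\in\Delta^0$. Set
\[
V=V_1\times\dots\times V_k\times E,
\]
with the product law, and let $T$ be the associated triangle group. Let $\rho:T\to Q$ be as in Proposition~\ref{prop:T}(5).

The groups $C$, $N$ and $A_x$ split according to the factors of $V$. We write $N_s$ and $A_{s,x}$ for the factors corresponding to $V_s$, and we put
\[
N^\circ=N_1\times\dots\times N_k.
\]
We also have $\widehat E\subseteq A$. Thus $\widehat E\times N^\circ$ is a subgroup of $N\subseteq P_1\subseteq T$. Let
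\[
T_0=\langle\widehat E,U\rangle\subseteq T,\qquad S=T_0\cap\ker\rho .
\]
The group $T_0$ is a quotient of $T(E,+)$, so it has property (T). It is infinite by Proposition~\ref{prop:T}(3). The same then holds for its finite-index subgroup $S$.

\paragraph*{Symmetries of the group algebra.} The spaces $V_1,\dots,V_k$ coincide as weighted spaces. So every permutation $\pi$ of $\{1,\dots,k\}$ acts on the set $V$ by permuting the factors, and this action preserves $C$. Proposition~\ref{prop:twist} gives an automorphism $\theta_\pi$ of $\CC T$, which is unitary on generators. From its description, we see that
\begin{equation}\label{eq:theta}
\theta_\pi|_{\CC T_0}=\mathrm{id},\qquad \theta_\pi(\CC N_s)=\CC N_{\pi(s)},\qquad\theta_\pi(\CC A_{s,x})=\CC A_{\pi(s),x}.
\end{equation}

\paragraph*{A peripheral subgroup.} We now find room in $T$ for the generators of a Coxeter group.

\begin{lemma}\label{lem:peripheral}
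There are elements $t_v\in e_vS$ and $a_v\in S$, for $v\in\Delta^0$, which freely generate a subgroup $F$, such that $H=\langle N^\circ,F\rangle$ is the free product $N^\circ*F$, and $T$ is hyperbolic relative to $H$.
\end{lemma}

\begin{proof}
Let $F$ be the abstract free group on letters $t_v,a_v$, and let $H=N^\circ*F$. Consider
\[
G=T*F=T*_{N^\circ}H .
\]
As $N^\circ$ is finite, $G$ is hyperbolic relative to $T$ and $H$. As $T$ is hyperbolic, $G$ is hyperbolic relative to $H$ \cite[Theorem~2.40]{Osi06}.

The group $S$ is infinite with property (T). So it is not virtually cyclic, and, being a subgroup of a hyperbolic group, it has an element of infinite order. This element is not conjugate into $H$, for otherwise it would fix an edge in the Bass--Serre tree of $T*_{N^\circ}H$. A nontrivial finite subgroup of $G$ fixes exactly one vertex in the Bass--Serre tree of $T*F$. If it is normalized by $S$, then $S$ fixes this vertex, so the subgroup lies in $T$. This is excluded by Proposition~\ref{prop:T}(4).

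We can thus apply Theorem~\ref{th:sc} to the elements $t_v^{-1}e_v$ and $a_v^{-1}$. The added relations say that $t_v=e_vw_v$ and $a_v=w'_v$, for some $w_v,w'_v\in S$. They just eliminate the generators of $F$, so the quotient is $T$. The lemma follows.
\end{proof}

\paragraph*{The quotients.} Let $n$ be a large integer, to be chosen below, and put
\[
r_v=a_v^{-n}t_va_v^{-n}\in T_0 .
\]
The elements $r_v,a_v$ form another basis of $F$. For $1\le s\le k$, consider the relations
\begin{equation}\label{eq:rel}
\begin{aligned}
&r_v^2=1, &&[r_v,r_w]=1\ \text{ for every edge $vw$ of $\Delta$},\\
&[r_v,A_{s,x}]=1\ \text{ for }x\in I(v),\qquad &&[r_v,N_{s'}]=1\ \text{ for }s'\neq s .
\end{aligned}
\end{equation}
Let $K_s$ be the normal subgroup of $H$ that they generate. We define
\[
\bar H_s=H/K_s,\qquad\Gamma_s=T/\ncl{K_s}.
\]
Let $W_s$ be the Coxeter group associated to $V_s$ in Section~\ref{sec:coxeter}, and let $N^\circ$ act on it through $N_s$. Write $F'$ for the free group on the $a_v$. By \eqref{eq:pres}, we have
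\begin{equation}\label{eq:Hbar}
\bar H_s=G_s*F',\qquad\text{where }G_s=W_s\rtimes N^\circ .
\end{equation}
In particular, $\bar H_s$ is hyperbolic.

\begin{lemma}\label{lem:deep}
Let $h\in H\setminus\{1\}$. If $n$ is large enough, then $h\notin K_s$ for every $s$.
\end{lemma}

\begin{proof}
Write $h=g_0t_{v_1}^{\epsilon_1}g_1\cdots t_{v_\ell}^{\epsilon_\ell}g_\ell$, with $\epsilon_i=\pm1$ and $g_i\in N^\circ*F'$, where $g_i\ne1$ whenever $(v_{i+1},\epsilon_{i+1})=(v_i,-\epsilon_i)$. Since $N^\circ*F'$ embeds in $\bar H_s$, we may assume that $\ell\ge1$. In $\bar H_s$, we have $t_v^{\epsilon}=a_v^{\epsilon n}r_va_v^{\epsilon n}$. So the image of $h$ is $h_0r_{v_1}h_1\cdots r_{v_\ell}h_\ell$, where
\[
h_0=g_0a_{v_1}^{\epsilon_1n},\qquad h_i=a_{v_i}^{\epsilon_in}g_ia_{v_{i+1}}^{\epsilon_{i+1}n}\ \ (0<i<\ell),\qquad h_\ell=a_{v_\ell}^{\epsilon_\ell n}g_\ell .
\]
We claim that for $n$ large and $0<i<\ell$, the normal form of $h_i$ in $N^\circ*F'$ begins and ends with a nontrivial element of $F'$. This is clear if $g_i\notin F'$. If $g_i\in F'$, we need to see that $h_i\ne1$. If $(v_{i+1},\epsilon_{i+1})=(v_i,-\epsilon_i)$, then $h_i$ is conjugate to $g_i\neq1$. Otherwise, $h_i$ has nonzero image in the abelianization of $F'$ for $n$ large. This proves the claim.

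Likewise, for $n$ large, $h_0$ ends and $h_\ell$ begins with a nontrivial element of $F'$. The image of $h$ is then a nonempty reduced word in $G_s*F'$.
\end{proof}

We fix $n$ so large that every $K_s$ is disjoint from the finite set given by Theorem~\ref{th:filling} for the pair $(T,H)$.

\subsection{Proof of Theorem~\ref{ti:main}}

\paragraph*{Hyperbolicity, property (T) and conjugacy classes.} By Theorem~\ref{th:filling}, the group $\Gamma_s$ contains $\bar H_s$ and is hyperbolic relative to it. Since $\bar H_s$ is hyperbolic, so is $\Gamma_s$ \cite[Corollary~2.41]{Osi06}. It has property (T) because it is a quotient of $T$.

An element of $\Gamma_s$ with finite conjugacy class centralizes a finite-index subgroup of $\bar H_s$. As $\bar H_s$ is infinite and almost malnormal, this element lies in $\bar H_s$. The free product \eqref{eq:Hbar} is ICC, so the element is trivial. Hence $\Gamma_s$ is ICC.

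\paragraph*{A torsion-free subgroup of finite index.} We have $\rho(a_v)=1$ and $\rho(r_v)=\rho(e_v)$. The $e_v$ are commuting involutions that centralize $N^\circ$, so their images satisfy \eqref{eq:rel}. Thus $\rho$ factors through a homomorphism $\Gamma_s\to Q$, whose kernel we denote by $\Lambda_s$. In particular, every finite subgroup of $T$ embeds in $\Gamma_s$.

Let $c:W_s\to\widehat E$ be the homomorphism that sends every $N_s$-translate of $r_v$ to $e_v$. A finite subgroup of $W_s$ is conjugate into the subgroup generated by a simplex of the nerve. The vertices of a simplex lie in distinct orbits, and the $e_v$ are independent. So $c$ is injective on finite subgroups. As $\rho$ is injective on $\widehat E\times N^\circ$, the kernel of $G_s\to Q$ is $\ker c$, which is torsion-free. By \eqref{eq:Hbar}, the kernel of $\bar H_s\to Q$ is torsion-free as well.

The kernels of the maps from $T$, $H$ and $\bar H_s$ to $Q$ are therefore torsion-free hyperbolic groups, and have finite cohomological dimension. The finite cover of the space $\mathcal Y$ of Lemma~\ref{lem:aspherical} corresponding to $\Lambda_s$ is a graph of classifying spaces of these three groups. By Mayer--Vietoris, $\Lambda_s$ has finite cohomological dimension, so it is torsion-free. This completes the proof of assertion (1).

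\paragraph*{The group algebras.} The kernel of $\CC T\to\CC\Gamma_s$ is the two-sided ideal generated by the following elements:
\begin{itemize}
\item $r_v^2-1$ for $v\in\Delta^0$, and $r_vr_w-r_wr_v$ for every edge $vw$ of $\Delta$;
\item $r_vy-yr_v$, where $y\in\CC A_{s,x}$ with $x\in I(v)$, or $y\in\CC N_{s'}$ with $s'\ne s$.
\end{itemize}
All the $r_v$ lie in $T_0$. By \eqref{eq:theta}, the automorphism $\theta_\pi$ maps this ideal onto the corresponding ideal for $\Gamma_{\pi(s)}$. Assertion (2) now follows from Corollary~\ref{cor:quotient}.

\paragraph*{The boundaries.} Let $M=\ZZ\Gamma_s$. Lemma~\ref{lem:aspherical} gives an exact sequence
\[
H^2(H;M)\to H^3(\Gamma_s;M)\to H^3(T;M)\oplus H^3(\bar H_s;M)\to H^3(H;M).
\]
Every finite subgroup of $T$ embeds in $\Gamma_s$. So $M$ is a free module over it, and has no cohomology in positive degrees. The group $T$ acts on a contractible $2$-complex with finite stabilizers, and $H=N^\circ*F$ acts on a tree with finite stabilizers. It follows that
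\[
H^3(T;M)=0,\qquad H^2(H;M)=H^3(H;M)=0 .
\]
Together with \eqref{eq:Hbar}, this gives
\[
H^3(\Gamma_s;\ZZ\Gamma_s)\cong H^3(\bar H_s;M)\cong H^3(G_s;M).
\]
The group $G_s$ is of type $FP_\infty$, and $M$ is a nonzero free $\ZZ G_s$-module. So the last group is a direct sum of copies of $H^3(G_s;\ZZ G_s)$. Since $W_s$ has finite index in $G_s$, we have $H^3(G_s;\ZZ G_s)\cong H^3(W_s;\ZZ W_s)$. By Proposition~\ref{prop:coxeter} and Example~\ref{ex:laws}, the torsion subgroup of $H^3(\Gamma_s;\ZZ\Gamma_s)$ has exponent $2^s$.

Finally, $H^3(\Gamma_s;\ZZ\Gamma_s)\cong\check H^2(\partial\Gamma_s;\ZZ)$ by the theorem of Bestvina and Mess \cite{BM}. This proves assertion (3). Quasi-isometric hyperbolic groups have homeomorphic boundaries, so the proof of Theorem~\ref{ti:main} is complete. \qed

\section{Applications to von Neumann algebras}\label{sec:vn}

\subsection{Torsion-free groups}

\begin{proof}[Proof of Corollary~\ref{ci:torsion-free}]
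Let $\Lambda_s\subseteq\Gamma_s$ be the torsion-free subgroup of finite index constructed above. It is nonelementary hyperbolic, hence ICC. It has property (T), and $\partial\Lambda_s=\partial\Gamma_s$. The inclusion $L\Lambda_s\subseteq L\Gamma_s$ has index $[\Gamma_s:\Lambda_s]$, and all the factors $L\Gamma_s$ are isomorphic.
\end{proof}

In particular, for all $s$ and $s'$ there is a nonzero $L\Lambda_s$-$L\Lambda_{s'}$-bimodule which has finite dimension on both sides. So the existence of such a bimodule does not force two torsion-free hyperbolic groups with property (T) to be commensurable, or even quasi-isometric.

\subsection{Non-standard automorphisms}

\begin{proof}[Proof of Theorem~\ref{ti:jones}]
Let $T$ be the triangle group of Section~\ref{sec:construction} for $k=2$, and let $\pi$ be the transposition. By Proposition~\ref{prop:trace}, the involution $\theta=\theta_\pi$ extends to an automorphism of $LT$. Assume that it is standard, say $\theta(u_g)=\chi(g)\,wu_{\delta(g)}w^*$.

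Since $\theta$ fixes $T_0$ pointwise, we have $u_gwu_{\delta(g)}^*=\chi(g)w$ for all $g\in T_0$. The modulus of the Fourier coefficients of $w$ is thus invariant under the action $\gamma\mapsto g\gamma\delta(g)^{-1}$ of $T_0$ on $T$. As these coefficients are square-summable, every point of their support has a finite orbit.

Let $\gamma,\gamma'$ be two points of the support. They are fixed by a common finite-index subgroup $S'\subseteq T_0$, so $\gamma'\gamma^{-1}$ centralizes $S'$. The group $S'$ is infinite with property (T), hence nonelementary. Its centralizer in the hyperbolic group $T$ is therefore finite, and it is trivial by Proposition~\ref{prop:T}(4). So $\gamma=\gamma'$, and $w$ is a scalar multiple of a group element. It follows that $\theta$ sends every group element to a scalar multiple of a group element.

Now let $a\in A$ be a character of order $4$ of the factor $V_2$. Its image $\theta(a)\in\CC A=\CC^V$ is the same function, viewed on the factor $V_1$. It takes the value $1$ at $0$, so it must be a character of $V$, depending only on the coordinate in $V_1$. But it takes the value $\sqrt{-1}$, while $V_1$ has exponent $2$. This is a contradiction.
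\end{proof}

\end{document}
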